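# A proper o-minimal expansion of the ordered group of rationals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $(\mathbb Q,<,+)$ has a proper o-minimal expansion, settling a question left open by Laskowski and Steinhorn in 1995. The expansion can be made to define any prescribed countable archimedean real closed field on an interval. We also show that every real closed field of countable cofinality, including the field of real algebraic numbers, has a proper o-minimal expansion, and that some real closed field has none. Both positive results come from fixing the small structure in advance and building a suitably generic function.

## 1. Introduction

Every o-minimal structure on $\mathbb R$ in a countable language has countable elementary substructures, but one usually has no control over what they are. This paper concerns the reverse problem: we fix a small ordered group or field and ask whether it carries any new o-minimal structure. We first explain our terminology.

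Block Gorman, Hieronymi and Kaplan [BHK] study an $\mathcal L_\beta$-structure $\mathcal B$ together with a subset $A$ that carries its own $\mathcal L_\alpha$-structure. Their key idea is to isolate a *Mordell-Lang condition*, which says that $\mathcal L_\alpha$ accounts for all $\mathcal L_\beta$-dependence in $A$. They phrase it using *challenges*, which couple a requirement in one language with a requirement in the other: if one *contender* solves a challenge inside $A$, then all contenders do. Combined with density and codensity, this reduces every formula to a boolean combination of special existential ones.

In [BHK] the pair is given and the condition is verified. Here only $A$ is given, and we borrow their terms for a loosely analogous list of requirements for constructing $\mathcal B$. Our contenders are functions. A theorem of Gabrielov in one construction, and a cell decomposition in the other, play a role similar to that of the back-and-forth system of [BHK].

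### The ordered group of rationals

Does $(\mathbb Q,<,+)$ have a proper o-minimal expansion? Laskowski and Steinhorn [LS] found several restrictions on such an expansion but did not decide whether one exists. As far as we know, the question has been open since. By [LS] and the trichotomy theorem [PS], a proper expansion must define a real closed field on an interval of $\mathbb Q$.

Weakly o-minimal examples are available. One is the structure induced by the real field on $2^{\mathbb Q}$, analyzed in [DG], but it defines irrational cuts. Johnson's recent field with a power function [Jo] misses o-minimality in the same way.

**Theorem A** (Theorem 3.4). *There is a non-affine analytic function $f:[0,1]\to[0,1]$ that permutes $\mathbb Q\cap[0,1]$ such that $(\mathbb Q,<,+,f)$ is o-minimal. Moreover, let $G$ be a nontrivial countable divisible archimedean ordered group and let $F$ be a countable archimedean real closed field. Then some o-minimal expansion of $G$ defines, on a bounded interval, an ordered field isomorphic to $F$.*

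Analytic functions with prescribed behavior on a countable set go back to Stäckel [St] and Franklin [Fr], and we use their method of successive interpolation. The new difficulty is that every definable point must be rational, not just every value of $f$.

### Real closed fields

To our knowledge the same question is also open for the field of real algebraic numbers. Our answer covers much more.

**Theorem B** (Theorem 5.3 and Corollary 5.4). *Every real closed field of countable cofinality has a proper o-minimal expansion. So does every structure of countable cofinality that is elementarily equivalent to an o-minimal expansion of the real field in a countable language. Moreover, the real field has a proper o-minimal expansion in which every real closed subfield is an elementary substructure.*

The new function is piecewise polynomial, with pieces accumulating at $0$. This shape is due to Le Gal and Rolin [LR], whose work is the closest to Theorem B. They work over $\mathbb R$ with algebraically independent Taylor coefficients, so their function does not live on a field of finite transcendence degree. Obtaining o-minimality from generic position follows Grigoriev [Gr] and Le Gal [LG], and our cell decomposition is modeled on Wilkie's [Wi].

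### A field with no proper expansion

The cofinality assumption cannot be dropped.

**Theorem C** (Theorem 6.2). *There is a real closed field with no proper o-minimal expansion.*

### Notation and conventions

An expansion is **proper** if it defines a set that is not definable, even with parameters, in the original structure. We write $\overline{\mathbb R}$ for the real ordered field and $I$ for the interval $[0,1]$ of the field at hand. Functions on $I^n$ are extended by zero when used to interpret function symbols. If $Y\subseteq K^{d+n}$ and $x\in K^d$, then $Y_x$ is the fiber over $x$. We use the basic theory of o-minimal structures [vdD2] freely.

## 2. Setup

In this section and the next, $G$ is a countable divisible subgroup of $\mathbb R$ containing $1$, and $F$ is a countable real closed subfield of $\mathbb R$. By Hölder's theorem this loses no generality in Theorem A. Set $\mathcal L_\alpha=\{<,+\}$ and $\mathcal L_\beta=\{<,+,\cdot\}$. Since $G\preceq(\mathbb R,<,+)$ and $F\preceq\overline{\mathbb R}$, and both contain $\mathbb Q$, we have the following density property.

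**Fact 2.1.** *The points with coordinates in $G$ are dense in every $\mathcal L_\alpha(G)$-definable subset of $\mathbb R^n$. The points with coordinates in $F$ are dense in every $\mathcal L_\beta(F)$-definable subset of $\mathbb R^n$.*

Let $\mathcal H$ be the real Banach space of bounded holomorphic functions on the disc $|z|<2$ that are real on the real axis, with the supremum norm. For $\varphi\in\mathcal H$ and $x\in I^n$, set
$$j^N\varphi(x):=\big(\varphi^{(k)}(x_i)\big)_{1\le i\le n,\ 0\le k\le N}.$$

**Definition 2.2.** A **challenge** of order $N$ is a pair $(P,Q)$, where $P\subseteq I^n$ is $\mathcal L_\alpha(G)$-definable and $Q\subseteq\mathbb R^{n(N+1)}$ is $\mathcal L_\beta(F)$-definable. A **solution** for $\varphi\in\mathcal H$ is a point $x\in P$ with $j^N\varphi(x)\in Q$. The solution is **small** if $x\in G^n$ and all entries of $j^N\varphi(x)$ lie in $F$.

**Definition 2.3.** A **contender** is a function $\varphi\in\mathcal H$ with $\varphi(0)=0$, $\varphi(1)=1$ and $\varphi'>0$ on $I$. It satisfies the **Mordell-Lang condition** if every challenge that has a solution for $\varphi$ has a small solution for $\varphi$.

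**Lemma 2.4.** *A contender satisfying the Mordell-Lang condition maps $G\cap I$ onto $F\cap I$.*

*Proof.* Use the challenges $(\{a\},\mathbb R)$ and $(I,\{u\})$ of order $0$, for $a\in G\cap I$ and $u\in F\cap I$. ∎

### 2.1. Existence

A **pinned ball** of radius $\varepsilon>0$ is a set of the form
$$\big\{\varphi\in\mathcal H:\ \|\varphi-g\|<\varepsilon\text{ and }j^M\varphi(a)=j^Mg(a)\text{ for all }a\in E\big\},$$
where $g\in\mathcal H$, the set $E\subseteq G\cap I$ is finite, and $j^Mg(a)\in F^{M+1}$ for all $a\in E$.

**Lemma 2.5.** *Let $U$ be a pinned ball and $(P,Q)$ a challenge. There is a pinned ball $U'$ of arbitrarily small radius, with closure contained in $U$, such that either the challenge has no solution for any member of $U'$, or it has a small solution for every member of $U'$.*

*Proof.* Let $U$ be given by $g,\varepsilon,E,M$, and let $N$ be the order of the challenge. If there is no solution for any member of $U$, shrink the radius. Otherwise, let $x$ be a solution for some $\varphi\in U$. List the elements of $E\cup\{x_1,\dots,x_n\}$ as $y_1<\dots<y_q$, write $x_i=y_{\sigma(i)}$, and set $M':=\max(M,N)$.

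Let $P'$ be the set of $y'\in I^q$ such that

- $y'_1<\dots<y'_q$,
- $y'_l=y_l$ whenever $y_l\in E$, and
- $(y'_{\sigma(1)},\dots,y'_{\sigma(n)})\in P$.

Let $Q'$ be the set of $(v_1,\dots,v_q)\in(\mathbb R^{M'+1})^q$ such that

- the first $M+1$ entries of $v_l$ are $j^Mg(y_l)$ whenever $y_l\in E$, and
- the first $N+1$ entries of $v_{\sigma(1)},\dots,v_{\sigma(n)}$ together form a point of $Q$.

Then $(P',Q')$ is a challenge of order $M'$, and $y$ is a solution for $\varphi$. By Fact 2.1, choose $y'\in P'\cap G^q$ close to $y$, and choose $v'\in Q'$ with entries in $F$ close to $j^{M'}\varphi(y)$.

By Hermite interpolation there is a unique polynomial $p$ of degree less than $q(M'+1)$ with $j^{M'}(\varphi+p)(y')=v'$. Its coefficients solve a linear system. The matrix of this system depends continuously on $y'$ and is invertible at $y'=y$. The right-hand side $v'-j^{M'}\varphi(y')$ tends to $0$ as $(y',v')$ tends to $(y,j^{M'}\varphi(y))$. We may therefore assume that $\|\varphi+p-g\|<\varepsilon$, and then $\varphi+p\in U$.

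Let $U'$ be a pinned ball of small radius with center $\varphi+p$, pinned to order $M'$ at $y'_1,\dots,y'_q$. Its closure lies in $U$, and $(y'_{\sigma(i)})_{i\le n}$ is a small solution for all of its members. ∎

**Proposition 2.6.** *Some contender satisfies the Mordell-Lang condition.*

*Proof.* Let $U_0$ be the ball of radius $1/2$ around the identity, pinned to order $0$ at $0$ and $1$. By Cauchy's estimate, its members are contenders. There are only countably many challenges. Apply Lemma 2.5 to each in turn, obtaining pinned balls $U_0\supseteq U_1\supseteq\cdots$ whose radii tend to $0$, with the closure of each contained in its predecessor. As $\mathcal H$ is complete, some $\varphi$ lies in all of them. This $\varphi$ is as required. ∎

## 3. Expansions of ordered groups

Fix a contender $\varphi$ satisfying the Mordell-Lang condition. Let $\xi:I\to I$ be the inverse of $\varphi|_I$. It is analytic on a neighborhood of $I$.

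**Fact 3.1** (Gabrielov [Ga]). *Let $\mathcal F$ be a collection of functions $I^n\to\mathbb R$, for varying $n$, each analytic on a neighborhood of its domain. Suppose that $\mathcal F$ is closed under partial differentiation. Then the theory of $(\overline{\mathbb R},\mathcal F)$ is model complete: every formula without parameters is equivalent to an existential formula without parameters.*

Every such structure is o-minimal, being a reduct of $\mathbb R_{\mathrm{an}}$ [DD].

We cannot put $\varphi$ itself into the language, because a challenge may impose only linear conditions on the points $x_i$. Instead we transport the group structure along $\varphi$. For $u,v\in I$ and $k\ge1$, set
$$m(u,v):=\varphi\Big(\frac{\xi(u)+\xi(v)}2\Big),\qquad d_k(u):=\varphi^{(k)}(\xi(u)).$$
Let $\mathbb R_\varphi:=(\overline{\mathbb R},m,d_1,d_2,\dots)$.

**Lemma 3.2.** *In $\mathbb R_\varphi$, every formula without parameters is equivalent to an existential formula without parameters.*

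*Proof.* The functions $m$ and $d_k$ are analytic near $I^2$ and $I$, respectively. The chain rule gives
$$d_k'=\frac{d_{k+1}}{d_1},\qquad \frac{\partial m}{\partial u}=\frac{d_1(m(u,v))}{2d_1(u)},\qquad \frac{\partial m}{\partial v}=\frac{d_1(m(u,v))}{2d_1(v)}.$$
Let $\mathcal F$ consist of $m$, the $d_k$, and all their partial derivatives. By induction, every member of $\mathcal F$ is a polynomial over $\mathbb Q$ in $m(u,v)$ and the functions $d_k(t)$ and $1/d_1(t)$, where $t\in\{u,v,m(u,v)\}$. Its graph is thus existentially definable in $\mathbb R_\varphi$ without parameters. Now apply Fact 3.1. ∎

**Proposition 3.3.** *The field $F$ is the underlying set of an elementary substructure of $\mathbb R_\varphi$.*

*Proof.* By Lemma 3.2 and the Tarski-Vaught test, it suffices to show that every satisfiable quantifier-free formula with parameters in $F$ is satisfied by a tuple from $F$.

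Introduce variables for subterms, and split into cases according to whether arguments lie in $I$. This reduces us to a conjunction, in variables $t=(t_1,\dots,t_r)$, of the following:

- a condition $t\in S$, where $S$ is $\mathcal L_\beta(F)$-definable;
- equations $m(t_a,t_b)=t_c$, where $a,b,c\le n$;
- equations $d_k(t_a)=t_c$, where $a\le n$ and $k\le N$.

Here $n\le r$, and $t\in S$ implies $t_1,\dots,t_n\in I$.

Substitute $t_a=\varphi(x_a)$ for $a\le n$. The equation $m(t_a,t_b)=t_c$ becomes $x_a+x_b=2x_c$. Let $P\subseteq I^n$ be defined by these linear equations. The equation $d_k(t_a)=t_c$ becomes $\varphi^{(k)}(x_a)=t_c$. Let $Q$ be the set of arrays $(v_{a,k})$ for which there is $t\in S$ such that
$$t_a=v_{a,0}\ \text{ for all }a\le n,\qquad t_c=v_{a,k}\ \text{ for each equation }d_k(t_a)=t_c.\tag{$*$}$$

Then $(P,Q)$ is a challenge with a solution for $\varphi$, so it has a small solution $x$. The array $v:=j^N\varphi(x)$ has entries in $F$ and lies in $Q$. Since $F\preceq\overline{\mathbb R}$, some $t\in S\cap F^r$ satisfies $(*)$. This $t$ satisfies the conjunction. ∎

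Let $\mathcal R$ be the expansion of $(\mathbb R,<,+,1)$ by all sets
$$S^\varphi:=\{x\in I^n:(\varphi(x_1),\dots,\varphi(x_n))\in S\},$$
where $S$ is semialgebraic over $\mathbb Q$. It is a reduct of $\mathbb R_{\mathrm{an}}$ and hence o-minimal.

**Theorem 3.4.** *The group $G$ is the underlying set of an elementary substructure $\mathcal G$ of $\mathcal R$. In particular, $\mathcal G$ is an o-minimal expansion of $(G,<,+)$. It defines an ordered field isomorphic to $F$ on $G\cap(0,1)$. It also defines the restriction of a non-affine analytic function $f:I\to I$ that permutes $G\cap I$.*

*Proof.* Let $\mathcal I$ be the structure on $I$ with the order, the constants $0$ and $1$, the midpoint operation $\operatorname{mid}(x,y)=(x+y)/2$, and the sets $S^\varphi$. The map $\varphi$ carries $\mathcal I$ to a structure that is definable without parameters in $\mathbb R_\varphi$. By Lemma 2.4 and Proposition 3.3, the set $G\cap I$ is an elementary substructure of $\mathcal I$.

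Consider the two-sorted disjoint union of $(\mathbb Z,<,+,1)$ and $\mathcal I$. Every formula in it is equivalent to a boolean combination of formulas in the separate sorts. Hence $\mathbb Z$ and $G\cap I$ together form an elementary substructure.

The bijection $x\mapsto(\lfloor x\rfloor,x-\lfloor x\rfloor)$ interprets $\mathcal R$ in this union without parameters. Indeed, for $x,y,z\in[0,1)$ and $e\in\{0,1\}$,
$$x+y=z+e\iff\operatorname{mid}(x,y)=\operatorname{mid}(z,e),$$
so addition with carry is definable. The bijection maps $G$ onto $\mathbb Z\times(G\cap[0,1))$. Therefore $G$ is an elementary substructure of $\mathcal R$, and in particular it is o-minimal.

Let $\theta:\mathbb R\to(0,1)$ be an increasing bijection that is semialgebraic over $\mathbb Q$. Then $\xi\circ\theta$ maps $F$ onto $G\cap(0,1)$. It carries the graphs of the field operations to sets of the form $S^\varphi$, so $\mathcal G$ defines a copy of $F$.

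Finally, set $f(x):=\xi(\varphi(x)^2)$. Its graph has the form $S^\varphi$, and it permutes $G\cap I$ because squaring permutes $F\cap I$. It is analytic, with $f(0)=f'(0)=0$ and $f(1)=1$, so it is not affine on any interval. By continuity, neither is its restriction to $G$. ∎

Every function definable in $(G,<,+)$ is piecewise affine, so the expansion by $f$ is proper. This proves Theorem A.

**Corollary 3.5.** *The group $(\mathbb Q,<,+)$ has $2^{\aleph_0}$ pairwise non-interdefinable o-minimal expansions. Moreover, for $G=\mathbb Q$ the pair $(\mathcal R,\mathbb Q)$ is NIP and every open set definable in it is definable in $\mathcal R$.*

*Proof.* Each $\mathcal G$ is a countable structure in a countable language, so it defines only countably many fields. But there are $2^{\aleph_0}$ pairwise non-isomorphic choices of $F$. The second statement holds because $(\mathcal R,\mathbb Q)$ is a dense pair; see [vdD1] and [BHK, Sections 4 and 5]. ∎

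## 4. Transfer between contenders

In this section and the next, $T_0$ is the theory of an o-minimal expansion of $\overline{\mathbb R}$ in a countable language $\mathcal L$, and $\mathcal K$ is a countable model of $T_0$. *Definable* means definable in $\mathcal K$ with parameters, and a *component* is a definably connected component. Since $K$ need not be archimedean, we cannot use analytic functions. We redefine challenges and contenders accordingly.

A **stratification** is a finite partition into definable $C^3$ submanifolds satisfying Whitney's conditions (a) and (b).

**Fact 4.1.**

1. *Given finitely many definable subsets of a definable set, that set has a stratification in which each of them is a union of strata.*
2. *The preimage of a stratification under a definable $C^3$ map transversal to all strata is a stratification.*
3. *The critical values of a definable $C^1$ map from a definable manifold to $K^d$ form a set with empty interior.*
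4. *Let $\Omega\subseteq K^d$ be an open cell. Suppose $\Omega\times I^n$ is stratified so that the projection to $\Omega$ is a submersion on every stratum, and let $Y$ be a union of strata. Then the projection $Y\to\Omega$ is an open map, and every fiber $Y_x$ has as many components as $Y$.*

Over $\mathbb R$, statement (1) is [DM, 4.8], statement (2) is standard, and (3) is the definable Sard theorem. Statement (4) follows from Thom's first isotopy lemma [GWPL, Ma], since $\Omega$ is contractible.

The number of components is definable in families. So each instance of (2)–(4) is first-order and passes to $\mathcal K$. To transfer (1), we need that over $\mathbb R$ finitely many formulas suffice to stratify all members of a definable family. This follows by induction on the dimension of the parameter set, which we may assume open. Stratify the total space. By (2) and (3), the slices stratify all members outside a parameter set of smaller dimension.

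### 4.1. Challenges

Let $w:K\to K$ be a definable $C^k$ function, and let $\|w\|_k$ be the maximum of $|w^{(i)}(x)|$ for $i\le k$ and $x\in I$. Let $m\ge1$ and assume $k\ge(m+1)n+3$. For $z\in K^n$, let $u_1,\dots,u_{mn}$ list each $z_i$ exactly $m$ times. The Hermite interpolant of $w$ at these nodes is
$$J^m_w(z):=\sum_{l=1}^{mn}w[u_1,\dots,u_l]\prod_{i<l}(X-u_i),$$
where brackets denote divided differences. We identify this polynomial with a point of $K^{mn}$.

The usual properties of divided differences hold in $\mathcal K$ by transfer. In particular, differentiating $w[u_1,\dots,u_l]$ with respect to $u_i$ repeats the node $u_i$. Also, $w$ and its interpolant have the same divided differences on every sublist of the nodes. Hence:

- **(J1)** $J^m_w(z)$ is linear in $w$ and depends only on the derivatives of $w$ of order less than $mn$ at the $z_i$. If $w$ is a polynomial of degree less than $mn$, then $J^m_w(z)=w$.
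- **(J2)** The map $J^m_w$ is $C^3$. On $I^n$, both $J^m_w$ and $DJ^m_w$ are bounded by $c\|w\|_k$, where $c\in\mathbb N$ depends only on $m$ and $n$.
- **(J3)** Both $DJ^m_w(z)$ and $J^m_w(z')$, for any subtuple $z'$ of $z$, are polynomial functions of $(z,J^{m+1}_w(z))$ that do not depend on $w$.

**Definition 4.2.** A **challenge** $Y$ is given by $m$, $n$ and a definable set $S\subseteq I^n\times K^{mn}$. Its set of **solutions** for $w$ is
$$Y(w):=\{z\in I^n:(z,J^m_w(z))\in S\}.$$
A **special set** $X$ is a challenge together with a coordinate projection, and $X(w)$ is the image of the solution set under that projection.

By (J3), we may increase $m$ and add dummy variables. So special sets are closed under finite unions, finite intersections, products and projections.

A **ball** is a set
$$U(g,k,\varepsilon):=\{w:K\to K\ :\ w\text{ is definable and }C^k,\ \|w-g\|_k<\varepsilon\},$$
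where $g$ is a polynomial over $K$ and $\varepsilon\in K^{>0}$. Its members are its **contenders**. Every polynomial in a ball is the center of a smaller ball with $k$ as large as we wish. We always take $k$ large enough for the challenges at hand.

A statement holds **generically** if every ball contains a ball in which it holds for all contenders. Objects introduced by the words "generically there is" may depend on the smaller ball, but not on the contender. Finitely many generic statements can be arranged one after another.

**Lemma 4.3.** *Let $\mathcal S$ be a stratification of $I^n\times K^{mn}$. Generically, the map $z\mapsto(z,J^m_w(z))$ is transversal to all strata of $\mathcal S$.*

*Proof.* Let $g$ be the center of a given ball. By Fact 4.1(3), there are arbitrarily small $p\in K^{mn}$ that are regular values of $(z,v)\mapsto v-J^m_g(z)$ on every stratum. View $p$ as a polynomial and set $g':=g+p$. By (J1), we have $J^m_{g'}=J^m_g+p$, so $g'$ has the required transversality.

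Let $\Xi$ be the set of triples $(z,v,L)$, with $L:K^n\to K^{mn}$ linear, such that the graph of $L$ and the tangent space of the stratum at $(z,v)$ do not span $K^{n+mn}$. By Whitney's condition (a), the definable set $\Xi$ is closed. The set
$$\{(z,J^m_{g'}(z),DJ^m_{g'}(z)):z\in I^n\}$$
is definable, closed, bounded and disjoint from $\Xi$. It therefore has positive distance from $\Xi$. By (J2), every contender in a small enough ball around $g'$ is transversal. ∎

We can now prove the Mordell-Lang condition for these challenges.

**Proposition 4.4.** *Let $Y$ be a challenge. Generically, the number of components of $Y(w)$ is independent of $w$. In particular, if one contender solves $Y$, then all do.*

*Proof.* Stratify $I^n\times K^{mn}$ so that $S$ is a union of strata, and take a ball $U$ as in Lemma 4.3. Let $w_0,w_1\in U$. Then $w_\tau:=w_0+\tau(w_1-w_0)$ lies in $U$ for all $\tau$ in some open interval $\Omega\supseteq[0,1]$.

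Pull the stratification back along $(\tau,z)\mapsto(z,J^m_{w_\tau}(z))$. This map is transversal for each fixed $\tau$. We thus obtain a stratification of $\Omega\times I^n$ on whose strata the projection to $\Omega$ is a submersion. By Fact 4.1(4), the sets $Y(w_0)$ and $Y(w_1)$ have the same number of components. ∎

Consequently, for a special set $X$, generically $X(w)$ is empty either for all contenders or for none, and its number of components has a bound independent of $w$.

### 4.2. Cell decomposition

**Lemma 4.5.** *Let $Y_1,\dots,Y_r$ be challenges with solutions in $I^d\times I^n$. Generically there is a special set $D$ with $D(w)\subseteq I^d$ such that:*

1. *$D(w)$ has empty interior and contains the boundary of $I^d$.*
2. *If $\Omega\subseteq I^d$ is an open cell disjoint from $D(w)$, then each projection $Y_i(w)\cap(\Omega\times I^n)\to\Omega$ is open, and all its fibers have as many components as its domain.*

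*Proof.* Take a common $m$ and a stratification compatible with the sets defining the $Y_i$. Apply Lemma 4.3. For each contender $w$, the pulled-back stratification of $I^{d+n}$ is compatible with the sets $Y_i(w)$.

Let $Z(w)$ be the set of points at which the projection to $K^d$, restricted to the stratum through the point, is not a submersion. The tangent space of that stratum at $z$ is a definable function of $z$, $J^m_w(z)$ and $DJ^m_w(z)$. So $Z$ is a challenge by (J3). Let $D$ be its projection to $I^d$.

Submersions are open maps, so $D(w)$ contains the boundary of $I^d$. The rest follows from Fact 4.1(3) and (4). ∎

A **piece** is a nonempty definable set that some coordinate projection maps homeomorphically onto an open cell. Thus a piece with interior is an open cell.

**Theorem 4.6.** *Let $X_1,\dots,X_r$ be special subsets of $I^d$. Generically there are special sets $C_1,\dots,C_s$ such that:*

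1. *The sets $C_j(w)$ partition $I^d$, and each is a piece, via a projection independent of $w$.*
2. *For all $i$ and $j$, either $C_j(w)\subseteq X_i(w)$ for all contenders, or $C_j(w)\cap X_i(w)=\emptyset$ for all contenders.*

*Proof.* It suffices to arrange that, for each $w$, every $C_j(w)$ is contained in or disjoint from every $X_i(w)$. Proposition 4.4, applied to the special sets $C_j\cap X_i$, then makes the alternative independent of $w$.

We use induction on $d$. The case $d=0$ is clear. Assume the theorem in dimensions at most $d$, and let the $X_i$ be special subsets of $I^{d+1}$. We shrink the ball finitely many times and suppress $w$ from the notation.

**Step 1.** Apply Lemma 4.5 to the challenges defining the $X_i$. We obtain a special set $B\subseteq I^{d+1}$ that has empty interior and contains $I^d\times\{0,1\}$. Every open cell in $I^{d+1}$ disjoint from $B$ is contained in or disjoint from each $X_i$. Write $B$ as the projection of a challenge $Z\subseteq I^{d+1}\times I^n$.

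**Step 2.** Apply Lemma 4.5 to $Z$, now over the base $I^d$, to obtain $D\subseteq I^d$. By induction, partition $I^d$ into special pieces compatibly with $D$. Each open piece $C$ is disjoint from $D$.

By Proposition 4.4, there is $N$, independent of $w$, that bounds the number of components of $Z\cap(C\times I^{1+n})$ for all such $C$. By the choice of $D$, the fiber $Z_x$ has at most $N$ components for $x\in C$. So whenever $B_x$ is finite, it has at most $N$ elements. Since $B$ has empty interior, this is the case for a dense set of $x\in C$.

The projection $Z\cap(C\times I^{1+n})\to C$ is open, and hence so is $B\cap(C\times I)\to C$. The set of $x\in C$ with $|B_x|>N$ is therefore open, and so it is empty.

**Step 3.** For $l\le k\le N$ and $i\le r$, the following subsets of $I^d$ are special:
$$\{x:\exists y_1<\dots<y_k\in B_x\},\qquad\{x:\exists y_1<\dots<y_k\in B_x\ \ (x,y_l)\in X_i\}.$$
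By induction, refine the partition of $I^d$ compatibly with them.

Let $C'$ be an open piece of the refinement. For $x\in C'$, the fiber $B_x$ has a fixed number $k$ of elements, independent of $x$ and $w$. Write them as
$$0=f_1(x)<\dots<f_k(x)=1.$$
Since $B\cap(C'\times I)\to C'$ is open and $k$ is constant, the $f_l$ are continuous.

The graphs of the $f_l$ and the bands between consecutive graphs are special pieces that partition $C'\times I$. Each graph is contained in or disjoint from each $X_i$ by the choice of the refinement. The same holds for each band by Step 1.

**Step 4.** Let $C'$ be a piece of the refinement that is not open. Its projection $\pi$ goes to $I^e$ for some $e<d$. The map $(x,y)\mapsto(\pi(x),y)$ embeds $C'\times I$ in $I^{e+1}$. Apply the induction hypothesis to the images of $C'\times I$ and of the sets $X_i\cap(C'\times I)$. Pulling back gives the required partition of $C'\times I$ into special pieces. ∎

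Fix a semialgebraic increasing bijection $\theta:K\to(0,1)$, and let it act on tuples coordinatewise.

**Corollary 4.7.** *Let $\chi(x)$ be an $\mathcal L(K)$-formula with an additional unary function symbol. Generically there is a special set $X$ such that $X(w)$ is the image under $\theta$ of the set defined by $\chi$ in $(\mathcal K,w|_I)$.*

*Proof.* This is clear for $\mathcal L(K)$-formulas and for the graph of the new function symbol. Special sets are closed under intersections and projections. By Theorem 4.6 they are generically closed under complements. Now use induction on unnested formulas. ∎

## 5. Expansions of real closed fields

Let $\mathcal L_H:=\mathcal L(K)\cup\{H\}$, where $H$ is a unary function symbol. Enumerate all $\mathcal L_H$-formulas as $\chi_0,\chi_1,\dots$, and enumerate $K^{>0}$ as $\delta_0,\delta_1,\dots$.

### 5.1. The construction

At stage $s$ we have definable functions $h_s$ and $\psi_s$, an element $a_s\in(0,1]$, and a ball $V_s$. The remaining candidates for $H$ are the restrictions to $I$ of the functions $h_s+\psi_sw$ with $w\in V_s$. Start with $h_0=0$, $\psi_0=1$, $a_0=1$ and any ball $V_0$. At stage $s$, make the following choices.

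1. By Corollary 4.7 and Proposition 4.4, choose a ball $U_s=U(g_s,k_s,\varepsilon_s)\subseteq V_s$ and a challenge $Y_s$ with two properties. First, for $w\in U_s$, a fixed projection of $Y_s(w)$ is the image under $\theta$ of the set defined by $\chi_s$ when $H$ is interpreted as $(h_s+\psi_sw)|_I$. Second, the number of components of $Y_s(w)$ is constant on $U_s$.

2. If $Y_s(g_s)\neq\emptyset$, choose $z_s\in Y_s(g_s)$. Choose $a_{s+1}>0$ smaller than $a_s$, than $\delta_s$, and than all nonzero coordinates of $z_s$.

3. Let $\beta_s(x):=(x(a_{s+1}-x))^{k_s+1}$ on $[0,a_{s+1}]$, and let $\beta_s:=0$ elsewhere. This function is $C^{k_s}$. Choose $V_{s+1}=U(0,k_s,\varepsilon)$ with $\varepsilon$ so small that $g_s+\beta_sV_{s+1}\subseteq U_s$.

4. Set $h_{s+1}:=h_s+\psi_sg_s$ and $\psi_{s+1}:=\psi_s\beta_s$.

Note that $\psi_s$ has no zeros in $(0,a_s)$. Set $H_t:=h_{t+1}|_I$. For $s\le t$, define
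$$w_{t,t}:=g_t,\qquad w_{s,t}:=g_s+\beta_sw_{s+1,t}\quad(s<t).$$
Then $w_{s,t}\in U_s$ and $H_t=(h_s+\psi_sw_{s,t})|_I$.

Let $E_r:=\{0\}\cup[a_{r+1},1]$. For $s\le r\le t$, the $C^{k_s}$ function $w_{s,t}-w_{s,r}$ vanishes outside $(0,a_{r+1})$. Its derivatives up to order $k_s$ therefore vanish on $E_r$. By (J1),
$$Y_s(w_{s,t})\text{ and }Y_s(w_{s,r})\text{ contain the same tuples from }E_r.\tag{$\dagger$}$$

The $H_t$ converge pointwise to a function $H:I\to K$ that is a polynomial on each interval $[a_{s+1},a_s]$. If $\mathcal N\succeq\mathcal K$ and $K$ is cofinal in $N$, then these intervals cover $(0,1]$ in $N$. So $H$ extends canonically to $\mathcal N$.

Let $T$ be the set of $\mathcal L_H$-sentences that hold in $(\mathcal K,H_t)$ for all sufficiently large $t$. In any model of $T$ in which $K$ is cofinal, the symbol $H$ is interpreted by the canonical extension.

**Lemma 5.1.** *The theory $T$ is complete and o-minimal, and $(\mathcal K,H)\models T$. In no model of $T$ is $H$ definable with parameters in the $\mathcal L$-reduct.*

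*Proof.* If $\chi_s$ is a sentence, then its truth value in $(\mathcal K,H_t)$ is the same for all $t\ge s$. So $T$ is complete and consistent.

Suppose that $\chi_s$ has one free variable and is satisfiable in $T$. Then $z_s$ is defined and its coordinates lie in $E_s$. By $(\dagger)$, we have $z_s\in Y_s(w_{s,t})$ for all $t\ge s$. So $T$ proves $\chi_s(c)$ for some $c\in K$. By the Tarski-Vaught test, $K$ is an elementary substructure of every model of $T$. Thus $(\mathcal K,H)\models T$.

For such $\chi_s$, the number of components of the set it defines in $(\mathcal K,H_t)$ is bounded for $t\ge s$. The bound is expressed by a sentence of $T$. Hence $(\mathcal K,H)$ is o-minimal, and so is every model of $T$ by [KPS].

Finally, let $\chi_s$ be the sentence saying that $H$ belongs to a given $\mathcal L$-definable family of functions with $e$ parameters. Suppose $\chi_s\in T$. Then $(h_s+\psi_sw)|_I$ belongs to this family for every $w\in U_s$. Let $w=g_s+p$, where $p$ ranges over a small open box of polynomials of degree at most $e$. Different $p$ give different functions, because $\psi_s$ has no zeros in $(0,a_s)$. So a definable subset of $K^e$ maps definably onto an open box in $K^{e+1}$, which is impossible. ∎

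### 5.2. Cofinal extensions

The next lemma shows that, in the absence of infinitesimals, $H$ creates no new dependence.

**Lemma 5.2.** *Let $\mathcal M\models T$ with $K$ cofinal in $M$. Then every $\mathcal L$-elementary substructure of $\mathcal M$ that contains $K$ is an $\mathcal L_H$-elementary substructure.*

*Proof.* Fix $s$. For $t\ge s$, the function $w_{s,t}$ equals $(H_t-h_s)/\psi_s$ on $(0,a_{s+1})$ and equals $g_s$ elsewhere. So a single $\mathcal L_H$-formula $\eta(z)$ defines $Y_s(w_{s,t})$ in $(\mathcal K,H_t)$ for all $t\ge s$.

The theory $T$ proves that the image of $\chi_s$ under $\theta$ is the given projection of $\eta$. By $(\dagger)$, it also proves that on tuples from $E_r$, where $r\ge s$, the formula $\eta$ agrees with an $\mathcal L(K)$-formula.

As $K$ is cofinal in $M$, every finite tuple from the unit interval of $M$ lies in some $E_r$. Thus the set defined by $\chi_s$ in $\mathcal M$ is a union of $\mathcal L(K)$-definable sets. This holds for every $s$, so the Tarski-Vaught test for $\mathcal L_H$ follows from the one for $\mathcal L$. ∎

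**Theorem 5.3.** *Let $\mathcal N\succeq\mathcal K$ with $K$ cofinal in $N$. Then $(\mathcal N,H)\models T$. In particular, $(\mathcal N,H)$ is a proper o-minimal expansion of $\mathcal N$.*

*Proof.* Consider the structures $\mathcal N'$ with $\mathcal K\preceq\mathcal N'\preceq\mathcal N$ and $(\mathcal N',H)\models T$. By Lemma 5.2, the inclusions between them are $\mathcal L_H$-elementary. So there is a maximal one, which we call $\mathcal N'$.

Suppose $a\in N\setminus N'$. Since $K$ is cofinal in $N$, the element $a$ is neither infinite over $N'$ nor infinitesimally close to an element of $N'$. Let $\mathcal M\models T$ be generated over $(\mathcal N',H)$ by an element $b$ realizing the cut of $a$.

We claim that $N'$ is cofinal in $M$. Otherwise, by exchange, $b=g(t)$ for some $t>N'$ and some function $g$ definable in $(\mathcal N',H)$. As $g$ has a limit in $N'\cup\{\pm\infty\}$ at infinity, $b$ would be infinite or infinitesimally close to an element of $N'$. This proves the claim.

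By Lemma 5.2, the $\mathcal L$-definable closure of $N'\cup\{b\}$ is a model of $T$. It is $\mathcal L$-isomorphic over $N'$ to the $\mathcal L$-definable closure of $N'\cup\{a\}$ in $\mathcal N$, and the isomorphism respects the canonical extensions of $H$. This contradicts maximality. ∎

**Corollary 5.4.** *Every model of $T_0$ of countable cofinality has a proper o-minimal expansion. The real field has a proper o-minimal expansion in which every real closed subfield is an elementary substructure.*

*Proof.* A model of countable cofinality has a countable cofinal elementary substructure $\mathcal K$, so Theorem 5.3 applies. For the second statement, let $T_0$ be the theory of real closed fields and let $K$ be the field of real algebraic numbers. Apply Theorem 5.3 and Lemma 5.2 to $\overline{\mathbb R}$. ∎

This proves Theorem B.

## 6. A real closed field with no proper o-minimal expansion

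We use the familiar technique of omitting cuts along a long chain. A cut in an ordered field is **Cauchy** if both sides are nonempty, neither side has an endpoint at the cut, and the two sides come arbitrarily close to each other. An ordered set is $\eta_1$ if for all countable subsets $A<B$ some element lies strictly between them. We write $L\langle c\rangle$ for the definable closure of $L\cup\{c\}$.

**Lemma 6.1.** *Let $L$ be an o-minimal expansion of a real closed field, and let $c$ realize a Cauchy cut of $L$. Then $L$ is dense in $L\langle c\rangle$.*

*Proof.* Every element has the form $g(c)$, where $g$ is definable over $L$ and is $C^1$ on a closed interval around $c$ with endpoints in $L$. On this interval $g$ is bounded and Lipschitz, with constants in $L$. So $L$ is cofinal in $L\langle c\rangle$, and $g(c)$ can be approximated arbitrarily well from $L$. ∎

**Theorem 6.2.** *There is a real closed field $K$ such that every set definable in an o-minimal expansion of $K$ is semialgebraic.*

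*Proof.* Let $\lambda:=2^{\aleph_0}$. We build a continuous chain $(K_\alpha)_{\alpha<\lambda^+}$ of real closed fields of size at most $\lambda$. To obtain $K_{\alpha+1}$, we adjoin one element at a time, taking the real closure after each:

1. If $\alpha$ has cofinality $\omega_1$, adjoin a realization $c_\alpha$ of a Cauchy cut of $K_\alpha$. Call the resulting field $K'_\alpha$.
2. Adjoin an element larger than everything so far.
3. Fill cuts generated by countable sets until the field is $\eta_1$. This is possible because $\lambda^{\aleph_0}=\lambda$.

To see that the cut in (1) exists, let $(\alpha_i)_{i<\omega_1}$ be increasing and cofinal in $\alpha$. The field $K_\alpha$ is $\eta_1$, and each $K_{\alpha_i}$ is bounded in it. So we can choose strictly nested closed intervals $J_i\subseteq K_\alpha$ such that $J_i$ misses $K_{\alpha_i}$ and has length infinitesimal over $K_{\alpha_i}$. These intervals determine a Cauchy cut.

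Let $K$ be the union of the chain. It is $\eta_1$.

**Claim.** *If $\alpha$ has cofinality $\omega_1$, then every Cauchy cut of $K_\alpha$ realized in $K$ is realized in $K'_\alpha$.*

Suppose not, and let $L\subseteq L\langle b\rangle$ be the first step at which such a cut becomes realized, say by $d$. Neither side of the cut is countably generated, because $K_\alpha$ has uncountable cofinality. As $L$ omits the cut, the same is true of the cut of $d$ over $L$. It is then true of the cut of $b$ over $L$, since $b$ is the image of $d$ under a monotone semialgebraic function.

Hence $L=K_\beta$ and $b=c_\beta$ for some $\beta>\alpha$. By Lemma 6.1, some element of $K_\beta$ differs from $d$ by an infinitesimal over $K_\alpha$. That element already realizes the cut, a contradiction. This proves the claim.

Now consider an o-minimal expansion of $K$. We may assume its language is countable. It is $\aleph_1$-saturated, since its order is $\eta_1$.

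Let $f:K\to K$ be definable. Let $Z_n$ be the set of points near which the graph of $f$ satisfies a nonzero polynomial equation of degree at most $n$. Suppose that no $Z_n$ is cofinite. By saturation, some interval $J$ misses all $Z_n$. Choose $\alpha$ of cofinality $\omega_1$ such that $K_\alpha$ is an elementary substructure of the expansion, over which $f$ and $J$ are defined. Let $c\in J$ be a translate of $c_\alpha$ by an element of $K_\alpha$.

By Lemma 6.1, $K_\alpha$ is dense in $K_\alpha\langle c\rangle$, computed in the expansion. So $f(c)$ either lies in $K_\alpha$ or realizes a Cauchy cut of $K_\alpha$. In the latter case, the claim gives an element of $K'_\alpha\subseteq K_\alpha\langle c\rangle$ in the same cut, and by density this element is $f(c)$. In both cases $f(c)$ is algebraic over $K_\alpha(c)$. Since $c\notin K_\alpha$, the resulting equation holds on an interval around $c$. This contradicts the choice of $J$.

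So some $Z_n$ is cofinite. Consider the vector space of polynomials of degree at most $n$ that vanish on the graph of $f$ near $x$. It can only grow when $x$ is moved slightly, and its dimension is piecewise constant. So the space itself is piecewise constant. It follows that $f$ satisfies a single nonzero polynomial equation on all of $K$.

Finally, we show by induction on $n$ that all definable subsets of $K^n$ are semialgebraic. The case $n=1$ is o-minimality. By cell decomposition, the step from $n$ to $n+1$ reduces to definable functions $f(x,y)$ with $x\in K^{n-1}$ and $y\in K$.

By saturation and definable choice, there is a definable family of nonzero polynomials $P_x$ of bounded degree with $P_x(y,f(x,y))=0$. Their coefficients are semialgebraic functions of $x$ by induction. For each $j$, the set of $(x,y)$ at which $P_x(y,\cdot)$ is nonzero and $f(x,y)$ is its $j$-th root is also semialgebraic by induction. The remaining points lie on finitely many graphs over subsets of $K^{n-1}$. On these, $f$ is a function of $x$ and is again semialgebraic by induction. Hence $f$ is semialgebraic. ∎

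## References

[BHK] A. Block Gorman, P. Hieronymi, E. Kaplan, *Pairs of theories satisfying a Mordell-Lang condition*, Fund. Math. 251 (2020).

[DD] J. Denef, L. van den Dries, *p-adic and real subanalytic sets*, Ann. of Math. 128 (1988).

[vdD1] L. van den Dries, *Dense pairs of o-minimal structures*, Fund. Math. 157 (1998).

[vdD2] L. van den Dries, *Tame topology and o-minimal structures*, Cambridge University Press, 1998.

[DG] L. van den Dries, A. Günaydın, *The fields of real and complex numbers with a small multiplicative group*, Proc. London Math. Soc. 93 (2006).

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[Fr] P. Franklin, *Analytic transformations of everywhere dense point sets*, Trans. Amer. Math. Soc. 27 (1925).

[Ga] A. Gabrielov, *Complements of subanalytic sets and existential formulas for analytic functions*, Invent. Math. 125 (1996).

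[GWPL] C. Gibson, K. Wirthmüller, A. du Plessis, E. Looijenga, *Topological stability of smooth mappings*, Lecture Notes in Math. 552, Springer, 1976.

[Gr] A. Grigoriev, *On o-minimality of extensions of ℝ by restricted generic smooth functions*, preprint, 2005.

[Jo] W. Johnson, *Weakly o-minimal fields have the exchange property but not generic differentiability*, arXiv:2606.08527.

[KPS] J. Knight, A. Pillay, C. Steinhorn, *Definable sets in ordered structures II*, Trans. Amer. Math. Soc. 295 (1986).

[LS] M. C. Laskowski, C. Steinhorn, *On o-minimal expansions of Archimedean ordered groups*, J. Symbolic Logic 60 (1995).

[LG] O. Le Gal, *A generic condition implying o-minimality for restricted $C^\infty$-functions*, Ann. Fac. Sci. Toulouse Math. 19 (2010).

[LR] O. Le Gal, J.-P. Rolin, *An o-minimal structure which does not admit $C^\infty$ cellular decomposition*, Ann. Inst. Fourier 59 (2009).

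[Ma] J. Mather, *Notes on topological stability*, Bull. Amer. Math. Soc. 49 (2012).

[PS] Y. Peterzil, S. Starchenko, *A trichotomy theorem for o-minimal structures*, Proc. London Math. Soc. 77 (1998).

[St] P. Stäckel, *Ueber arithmetische Eigenschaften analytischer Functionen*, Math. Ann. 46 (1895).

[Wi] A. J. Wilkie, *A theorem of the complement and some new o-minimal structures*, Selecta Math. 5 (1999).
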